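\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{re}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ex}{\mathbf{e}_x}
\newcommand{\ey}{\mathbf{e}_y}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\Pm}{\mathrm{Pm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{Failure of the vanishing dissipation limit for 2D MHD\\ by Hartmann friction at a flat wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We give a negative answer to Kato's inviscid limit problem for the 2D incompressible MHD equations in a flat channel with no-slip, pseudo-vacuum walls, at every fixed magnetic Prandtl number. We construct smooth solutions whose initial velocity converges in $L^2$ to a uniform stream, and whose magnetic field and external forces tend to zero in $L^\infty_tL^2_x$, but which do not converge to that stream. A vanishing amount of magnetic energy ties the fluid to the wall through Hartmann layers, and a separated region invades the channel at a speed independent of the viscosity. The skin friction and the dissipation rate have explicit positive limits.

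\section{Introduction}
In the channel $\Omega=(\R/\mathbb{Z})\times(0,1)$, the incompressible MHD equations read
\begin{align}\label{MHD}
\left\{\begin{array}{l}
\partial_tu+u\cdot\nabla u-b\cdot\nabla b+\nabla P-\nu\Delta u=f,\\
\partial_tb+u\cdot\nabla b-b\cdot\nabla u-\eta\Delta b=g,\\
\dv u=\dv b=0.
\end{array}\right.
\end{align}
Here $u=(u_1,u_2)$ is the velocity, $b=(b_1,b_2)$ the magnetic field and $P$ the total pressure, while $f$ and $g$ are external forces with $\dv g=0$. The magnetic Prandtl number $\Pm=\nu/\eta$ is fixed. On the walls we impose
\begin{align}\label{BC}
u=0,\qquad b_1=0\qquad\mbox{at } y=0,1.
\end{align}
The second condition is the pseudo-vacuum condition, the usual local model of an insulating wall. No magnetic field is applied from outside.

For $\nu=\eta=0$ and $f=g=0$, the uniform stream
\begin{align}\label{ideal}
u=U\ex,\qquad b=0
\end{align}
is a smooth steady solution. Suppose that $\nu\to0$, that the initial data converge to (\ref{ideal}) in $L^2$, and that the forces tend to zero in $L^1_tL^2_x$. Must the solutions converge to (\ref{ideal}) in $L^\infty_tL^2_x$? This is the inviscid limit problem in the form that Kato \cite{K} considered for the Navier--Stokes equations. Without walls the answer is yes, by Gronwall's inequality. With walls, any boundary layer expansion about (\ref{ideal}) implies this convergence. Our main result is that it can fail.

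\begin{thm}\label{THM}
Let $\Pm>0$ and $0<V<U$. Set
\[
c=\frac{\sqrt{15}}{8}(U-V),
\]
and let $0<T<1/(2c)$. For all small $\nu>0$ there is a solution $(u^\nu,b^\nu,P^\nu)$ of (\ref{MHD})--(\ref{BC}) with forces $(f^\nu,g^\nu)$, smooth on $[0,T]\times\overline\Omega$, such that the following hold as $\nu\to0$.

{\rm(i)} The data converge, and the magnetic field and the forces vanish:
\[
\|u^\nu(0)-U\ex\|_{L^2}+\sup_{0\le t\le T}\big(\|b^\nu\|_{L^2}+\|f^\nu\|_{L^2}+\|g^\nu\|_{L^2}\big)\to0.
\]
Moreover, $b^\nu$ is uniformly bounded and is supported in wall layers whose thickness tends to zero.

{\rm(ii)} For every $t\in[0,T]$, $u^\nu(t)$ converges weakly in $L^2$ to the field equal to $V\ex$ within distance $ct$ of the walls and to $U\ex$ elsewhere, and
\begin{align}\label{sep}
\|u^\nu(t)-U\ex\|^2_{L^2}\to\frac{\sqrt{15}}{2}(U-V)^3\,t.
\end{align}

{\rm(iii)} For every $t\in[0,T]$, the skin friction and the dissipation rate satisfy
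\[
\nu\int_0^1\partial_yu_1^\nu(t,x,0)\,dx\to c(U-V),\qquad
\nu\|\nabla u^\nu\|_{L^2}^2+\eta\|\nabla b^\nu\|_{L^2}^2\to2cV(U-V).
\]
\end{thm}

The forces do no work in the limit, so all the dissipated energy is taken from the stream. By choosing $V$ small, one removes an arbitrarily large fraction of the flow rate in a time of order $1/U$.

\begin{re}\rm
The order $U^3t$ in (\ref{sep}) is optimal. Let $0<Ut\le1/2$, and let $\bar U(y)$ vanish on the walls, equal $U$ at distance greater than $Ut$ from them, and satisfy $|\bar U'|\le C/t$. For any family satisfying (i), the energy $E$ of $(u^\nu-\bar U\ex,b^\nu)$ obeys $E'\le(C/t)E+o(1)$ on $[0,t]$. Hence $E(t)\le CU^3t+o(1)$.
\end{re}

\begin{re}\rm
One may take the initial data to be exactly (\ref{ideal}) for all $\nu$, with forces tending to zero in $L^1_tL^2_x$. Let $(u^0,0)$ be the unforced shear solution with these data, and pass from it to $(u^\nu,b^\nu)$ by a convex combination with weight $\chi(t/\theta)$ on $[0,\theta]$. The new forces consist of $\theta^{-1}\chi'(u^\nu-u^0,b^\nu)$ and of quadratic terms. The former is small in $L^1_tL^2_x$ by (i), and the latter tend to zero there as $\theta\to0$ for fixed $\nu$.
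\end{re}

\begin{re}\rm
Extended as independent of a third variable, the solutions give the same result in 3D. An applied uniform tangential field of any strength may be added in that direction, since it does not enter the equations.
\end{re}

\begin{re}\rm
The forces are small only in the natural norm of the energy method, and we do not know whether they can be removed. The proof needs magnetic flux through the wall. It does not settle Kato's problem for the Navier--Stokes equations, or for walls on which $b_2=0$.
\end{re}

We now recall some earlier work. For the Navier--Stokes equations, Kato \cite{K} showed that convergence is equivalent to the vanishing of the dissipation in a layer of thickness $\nu$. Convergence is known for analytic data \cite{SC}, for vorticity initially away from the wall \cite{Mae}, and for Gevrey perturbations of concave shear layers \cite{GMM}. The Prandtl expansion can be unstable in $L^\infty$ \cite{G,GN}, but those instabilities stay in thin layers and vanish in $L^2$. Vasseur and Yang \cite{VY1,VY2} bounded any possible discrepancy in energy by $CU^3t$. A discrepancy of this order occurs for weak Euler solutions obtained by convex integration \cite{Sz,BSW}, which are not known to be viscous limits. Anomalous dissipation has been established for 3D flows without walls under forces that do not vanish \cite{BD}, and for a hydrostatic model with horizontal viscosity \cite{BBT}.

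For MHD, the literature mostly exhibits the magnetic field as a stabilizing agent. G\'erard-Varet and Prestipino \cite{GP} derived the Hartmann, Shercliff and mixed boundary layer models. Xie and Yang \cite{XY} proved that, in the Prandtl--Hartmann model, the damping due to a transverse field makes the Hartmann profile globally stable under small analytic perturbations. The stability of Ekman--Hartmann layers was studied in \cite{DDG}, and the Prandtl ansatz was justified in Sobolev spaces under a non-degenerate tangential field in \cite{LXY}. Other convergence results and criteria of Kato type can be found in \cite{WX,NTTZ}. We know of no example in the literature in which the limit fails in the energy norm, with a fixed smooth wall, a fixed $\Pm$ and a smooth ideal solution.

The point of this paper is that the Hartmann layer, which stabilizes the flow in \cite{XY}, can also destroy the limit. It transmits a wall stress that does not depend on $\nu$. It does so even when the normal field alternates in sign and extends only a small distance into the fluid, so that its energy is small. What remains is to carry this stress across a growing region by an almost ideal flow. We use thin parallel streams with velocities $-2e$, $2e$ and $0$, where $e$ is an oblique unit vector. Fresh fluid enters the first stream at a front that moves with velocity $e$. It turns into the second stream near the wall, turns again at the front, and then remains at rest. The turns are potential flows guided by solid bodies, and we prove that each body can be replaced by fluid at the cost of a force that is arbitrarily small in $L^2$.

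Several ideas come from elsewhere. Steering an ideal fluid by forces that are small in $L^2$ goes back to Shnirelman \cite{Sh}, whose times are long, whereas ours must stay fixed. Producing a stress by fast oscillations is the basic step of convex integration \cite{DS}. The correspondence between trusses and convex polyhedral Airy functions is classical, see \cite{Mi}, as are struts meeting at hydrostatic nodes \cite{Ma}. The jump relation across a Hartmann layer is due to Stewartson \cite{St}.

Section 2 shows how to replace bodies by fluid and constructs a turn. Section 3 builds the steady flows at the wall and at the front, with uniform estimates. In Section 4 we assemble them and add the Hartmann layers. Constants $C$ may change from line to line, and $C_w$ may depend on the small parameter $w$.

\section{Preliminaries}
We write $z=(x,y)$, $\nabla^\perp=(-\partial_y,\partial_x)$ and
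\[
\cR(u,b,P)=u\cdot\nabla u-b\cdot\nabla b+\nabla P.
\]
In this section and the next we work on a cylinder $\cC=(\R/L\mathbb{Z})\times\R$, and $\|\cdot\|$ is the $L^2$ norm over one period. Outward unit normals are denoted by $\sN$. Fix a smooth nondecreasing $\zeta_0$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $r_1>0$ and $K\geq1$, the logarithmic cutoff $\zeta_K(r)=\zeta_0(K^{-1}\log(r_1/r))$, $r=|z|$, equals $1$ near the origin, vanishes for $r\ge r_1$, and satisfies
\begin{align}\label{log}
r|\zeta_K'|\le C/K,\qquad\|\nabla\zeta_K\|^2+\|\nabla^2(x\zeta_K)\|^2\le C/K.
\end{align}

A \emph{bar} is a closed rectangle or a closed annular sector. It carries a function $\xi$ with $|\nabla\xi|=1$, namely a Cartesian coordinate along one of its axes or the distance to the centre. Put $\bn=\nabla\xi$ and $\bt=\nabla^\perp\xi$. The two edges tangent to $\bt$ are its \emph{sides}, and the other two are its \emph{ends}.

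\begin{lem}\label{L1}
Let $B_i$ be finitely many bars with disjoint interiors, and let $\sigma_i$ be smooth and positive on $B_i$. Suppose that
\[
S=pI+\sum_i1_{B_i}\sigma_i\,\bt_i\otimes\bt_i
\]
is bounded and compactly supported in an open set $\mathcal O$, and that $\dv S\in L^2$. Then for every $\delta>0$ there are $v,\pi\in C_c^\infty(\mathcal O)$ with $\dv v=0$ and
\[
\|v\cdot\nabla v+\nabla\pi-\dv S\|\le\delta,\qquad\|v\|^2\le\sum_i\int_{B_i}\sigma_i+\delta.
\]
\end{lem}
\pf First multiply $S$ by $\prod_j(1-\zeta_K(|z-z_j|))^2$, where the $z_j$ are the corners of the bars. By (\ref{log}), $\dv S$ changes little in $L^2$ if $r_1$ is small and $K$ is large. Now $\sigma_i=\alpha_i^2$, where $\alpha_i$ is smooth on $B_i$ and vanishes near its corners.

Next we make $\alpha_i$ vanish near $\partial B_i$. For each edge, let $d\ge0$ be the Cartesian or polar coordinate that vanishes on it, and put $\rho=\zeta_0(d/\theta-1)$. At a side, subtract $1_{B_i}\alpha_i^2(1-\rho^2)\,\bt\otimes\bt$ from $S$. At an end, add $1_{B_i}\alpha_i^2(1-\rho^2)\,\bn\otimes\bn$. In both cases $\alpha_i$ is replaced by $\rho\alpha_i$, and in the second case $p$ changes as well. The vector appearing in the correction is tangent to the edge and to the level sets of $\rho$. Hence the divergence of the correction has no singular part, is bounded uniformly in $\theta$, and is supported in a set of area $O(\theta)$.

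We may therefore assume that $\alpha_i$ is smooth with compact support in the interior of $B_i$. Then $\nabla p\in L^2$, and after mollification $p$ is smooth. In each bar put $A=\sqrt2\alpha_i$ and
\[
v=\nabla^\perp\big(N^{-1}A\sin N\xi\big)=A\bt\cos N\xi+N^{-1}\nabla^\perp A\,\sin N\xi.
\]
We have $\dv\bt=0$, $\nabla^\perp A\cdot\nabla\xi=-\bt\cdot\nabla A$, and $\bt\cdot\nabla\bt=k\bn$ with $k=0$ or $k=-1/\xi$. Consequently,
\begin{align*}
v\cdot\nabla v&=A(\bt\cdot\nabla A)\bt+kA^2\cos^2(N\xi)\,\bn+O(N^{-1})\\
&=\dv(\alpha_i^2\,\bt\otimes\bt)+\nabla\Big(\frac{kA^2}{4N}\sin2N\xi\Big)+O(N^{-1}).
\end{align*}
Absorb the gradient into $\pi$ and take $N$ large. \qed

The next lemma says that a body in equilibrium under a pressure load can be made of fluid. The function $\Phi$ is an Airy stress function of the body.

\begin{lem}\label{L2}
Let $\Sigma\subset\cC$ be a bounded smooth domain which is either simply connected or an annulus winding around $\cC$. Assume that no component of $\partial\Sigma$ is a circle or a line. Lift $\Sigma$ to $\R^2$, as a single copy in the first case and as a periodic strip in the second. Let $P\in C^\infty(\cC)$ and $\Phi\in C^\infty(\R^2)$ satisfy
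\begin{align}\label{airy}
|\nabla^2\Phi|\le M\ \mbox{ in }\R^2,\qquad d(\nabla\Phi)=P\,dz\ \mbox{ along }\partial\Sigma,
\end{align}
with $\nabla^2\Phi$ periodic in the second case. Then for every $\delta>0$ and every open $\mathcal O\supset\overline\Sigma$ there are $v,\pi\in C_c^\infty(\mathcal O)$ with $\dv v=0$ and
\[
\|v\cdot\nabla v+\nabla\pi+1_\Sigma\nabla P\|\le\delta,\qquad\|v\|^2\le(4M+3)|\Sigma|.
\]
\end{lem}
\pf Add $(M+1)|z|^2/2$ to $\Phi$, and put $\mu=P+M+1$. Then $I\le\nabla^2\Phi\le(2M+1)I$, and along $\partial\Sigma$ we have $d(\nabla\Phi)=\mu\,dz$ and $\mu\ge1$. Constants below are independent of the small parameter $h$.

\emph{Step 1. A chain of paraboloids.} Divide one turn of each boundary component into $J$ arcs of equal length $h(1+o(1))$ by points $z_0,\dots,z_J$. Starting from $(\phi_0,g_0)=(\Phi,\nabla\Phi)(z_0)$, define
\[
Q_j(z)=\phi_j+g_j\cdot(z-z_j)+\frac{\mu_j}2|z-z_j|^2,\qquad(\phi_{j+1},g_{j+1})=(Q_j,\nabla Q_j)(z_{j+1}).
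\]
If $\mu_j$ is the value of $\mu$ at the midpoint of the $j$-th arc, the midpoint and trapezoidal rules give
\begin{align}\label{jet}
(\phi_j,g_j)=(\Phi,\nabla\Phi)(z_j)+O(h^2).
\end{align}
Adding $\vartheta(z_j)$ to $\mu_j$ changes $(\phi_J,g_J)$ linearly, by a Riemann sum for
$\big(\int\vartheta\,(z_J-z)\cdot dz,\ \int\vartheta\,dz\big)$.
This map of $\vartheta$ is onto $\R^3$, because a nontrivial relation $(a+a_0z)\cdot dz=0$ would put the curve on a circle or a line. So a change of size $O(h^2)$ in the $\mu_j$ preserves (\ref{jet}) and makes it exact at $j=J$. The chain then closes. In the second case it continues with $\mu_{j+J}=\mu_j$, and under translation by $L\ex$ the $Q_j$ gain the same affine function as $\Phi$.

\emph{Step 2. A truss.} Let $c_j$ be the point on the inner side of the chord $[z_j,z_{j+1}]$ that is equidistant from its endpoints and sees it at a right angle. Let $R_j=|z_j-c_j|$, and let $A_j$ be the quarter circle with centre $c_j$ from $z_j$ to $z_{j+1}$. These arcs bound a domain $D$ which differs from $\Sigma$ only within $O(h)$ of $\partial\Sigma$. The functions
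\[
F_j=Q_j-\frac{\mu_j}{2}\big(|z-c_j|^2-R_j^2\big)
\]
are affine, and $F_j=Q_j$ on $A_j$. Put $H=\max_jF_j$, the maximum being over all boundary components. We claim that, for small $h$, only $F_j$ attains the maximum in the interior of $A_j$, and exactly $F_{j-1}$ and $F_j$ attain it at $z_j$.

By (\ref{jet}) and the convexity of $\Phi$,
\[
F_i(z)\le\Phi(z)-\tfrac12|z-z_i|^2+Ch|z-z_i|+Ch^2,
\]
while $F_j\ge\Phi-Ch^2$ on $A_j$. This excludes all $i$ with $|z_i-z_j|\ge C'h$, for a large fixed $C'$. For the other $i$, rescale lengths by $h$. On $A_j$ we have
\[
F_i-F_j=Q_i-Q_j+\frac{\mu_i}2\big(R_i^2-|z-c_i|^2\big),
\]
and $h^{-2}(Q_i-Q_j)=O(h)$ in $C^1$ in the rescaled variables. In the limit the centres are $(i+\frac12,-\frac12)$, the radii are $1/\sqrt2$, and $A_j$ is the part of the $j$-th circle above the horizontal axis. This arc meets another closed disc only if $i=j\pm1$, only at an endpoint, and transversally. Since $F_{j-1}(z_j)=F_j(z_j)$ exactly, the claim follows.

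Thus $H$ is convex and piecewise affine, and its edges meet $\partial D$ only at the points $z_j$, one edge at each. The sum over the edges in $D$ of the length times the jump of $\nabla H$ equals
\begin{align}\label{mass}
\int_{\partial D}\partial_\sN H=\int_{\partial D}\partial_\sN\Phi+O(h)\le(4M+2)|\Sigma|+O(h).
\end{align}
In the second case this is understood per period, $\nabla H-\nabla\Phi$ being periodic.

\emph{Step 3. Thickening the truss.} Let $\lambda=h^2$. By Moreau's theorem \cite{Mo}, each point of $\R^2$ can be written in exactly one way as $z+\lambda g$ with $g\in\partial H(z)$. Under this correspondence a face of $H$ is translated, an edge becomes a rectangle whose width is $\lambda$ times the jump of $\nabla H$, and a vertex becomes a convex polygon. Keep the pieces that come from $z\in D$, and add two more for each $j$:
\begin{itemize}
\item the triangle with vertices $z_j+\lambda\nabla F_{j-1}$, $z_j+\lambda\nabla F_j$ and $z_j+\lambda g_j$;
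\item the annular sector with inner side $A_j+\lambda\nabla F_j$ and outer radius $(1+\lambda\mu_j)R_j$.
\end{itemize}
The triangle closes the end of the rectangle that arrives at $z_j$. Since $\nabla Q_j-\nabla F_j=\mu_j(z-c_j)$, its other two sides are exactly the ends of the two adjacent sectors. By the limiting picture of Step 2, the pieces do not overlap for small $h$, and consecutive outer arcs meet at an angle close to $\pi/2$. In the second case the figure has period $L\ex+O(\lambda)$, and a similarity $I+O(\lambda)$ restores the period $L\ex$. Call the union of the pieces $\tilde D$.

Define a stress $\mathcal T$ on $\tilde D$ as follows. It is $0$ on the faces and $\lambda^{-1}I$ on the polygons and triangles. On a rectangle it is $\lambda^{-1}\bt\otimes\bt$, with $\bt$ along the original edge. On the $j$-th sector it is
\[
\lambda^{-1}\big(\bt\otimes\bt+(1-R_j/r)\,\bn\otimes\bn\big),
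\]
where $r$ is the distance to the centre. Each of these fields is divergence free, and the tractions match across all interior interfaces. On the outer side of the $j$-th sector the traction is normal and equals $\mu_j/(1+\lambda\mu_j)$.

\emph{Step 4. Matching with the exterior.} Near the $j$-th sector, the function $q_j=\mu_j/(1+\lambda\mu_j)-\mu$ is $O(h)$ and has bounded gradient. Let $\rho_j$ be the distance to the two outer corners of this sector. Choose a smooth $\chi_j$ with values in $[0,1]$, supported within $Ch$ of the sector, such that $\chi_j=1$ on the part of the sector where $\rho_j\ge C\lambda h$, $\chi_j=0$ on all other outer arcs, and $|\nabla\chi_j|\le C/(\lambda h+\rho_j)$. Set
\[
S=\sum_j\chi_jq_jI\ \mbox{ outside }\tilde D,\qquad S=\mathcal T-\mu I\ \mbox{ in }\tilde D,
\]
and on the $j$-th sector subtract from $S$ the term
\[
(1-\chi_j)\,q_j\,\frac{r-R_j}{\lambda\mu_jR_j}\,\bn\otimes\bn.
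\]
All tractions now match. The subtracted term has gradient $O(1/\lambda)$ on a set of area $O(\lambda^2h^2)$. Also $\|\nabla(\chi_jq_j)\|^2\le Ch^2\log(1/h)$. There are $O(1/h)$ indices and the supports have bounded overlap, so
\[
\|\dv S+1_\Sigma\nabla P\|^2\le Ch\log(1/h).
\]
The field $S$ has the form required in Lemma \ref{L1}, with the rectangles and sectors as bars. The rectangles contribute at most (\ref{mass}) to $\sum_i\int\sigma_i$, up to $O(h)$, and the sectors contribute $O(h)$. Take $h$ small and apply Lemma \ref{L1}. \qed

Finally, we construct a U-turn whose inner body feels no force. We use Cartesian coordinates $(n,s)$.

\begin{lem}\label{L3}
Let $0<w\le1/8$ and $\gamma=1/(1-2w)$. There are smooth, closed, simply connected sets $\mathsf K\subset\operatorname{int}\mathsf O$ with the following properties. They are even in $n$, bounded below in $s$ and contained in $\{|n|\le1-w\}$. For large $s$ they coincide with $\{|n|\le w\}$ and $\{|n|\le1-w\}$ respectively. The bounded harmonic function $\psi$ in $\mathsf O\setminus\mathsf K$ with $\psi=0$ on $\partial\mathsf K$ and $\psi=1$ on $\partial\mathsf O$ satisfies
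\begin{align}\label{free}
\int_{\partial\mathsf K}\big(|\nabla\psi|^2-\gamma^2\big)\sN=0.
\end{align}
\end{lem}
\pf Let $\mathsf O$ consist of a chamber joined to the straight part by a neck of half-width $1/4$. Let $\mathsf K_0$ have a head that lies in the chamber and is wider than the neck. The translates $\mathsf K_d$ of $\mathsf K_0$ along the $s$-axis remain in $\operatorname{int}\mathsf O$ for $d$ in a bounded maximal interval $(d_-,d_+)$ containing $0$. By separation of variables, the corresponding $\psi_d$ converges exponentially to $\gamma(|n|-w)$ as $s\to\infty$. For a large fixed $s_0$ put
\[
\mathcal J(d)=\int_{s<s_0}\big(|\nabla\psi_d|^2+\gamma^2\big)+\int_{s>s_0}\big|\nabla(\psi_d-\gamma|n|)\big|^2,
\]
the integrals being taken in $\mathsf O\setminus\mathsf K_d$. The last integral equals $\int_{s>s_0}(|\nabla\psi_d|^2-\gamma^2)$, and the domain varies only in a compact set. Hadamard's formula for the Dirichlet integral gives
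\[
\mathcal J'(d)=\int_{\partial\mathsf K_d}\big(|\nabla\psi_d|^2-\gamma^2\big)\sN_s.
\]
At $d=d_\pm$ the two boundaries are tangent at some point. At distance $\xi$ from that point the gap between them is at most $C(|d-d_\pm|+\xi^2)$. The Dirichlet integral is at least the integral in $\xi$ of the reciprocal of the gap, so $\mathcal J\to\infty$ as $d\to d_\pm$. At a minimum of $\mathcal J$ the $s$-component of (\ref{free}) holds. The $n$-component holds by symmetry. \qed

\section{Steady Flows and Uniform Estimates}
Fix $V>0$ and put $b_*=V\sqrt{\Pm}$. For small $w>0$ define
\[
\gamma=\frac1{1-2w},\qquad\Theta=\frac{11\gamma}3,\qquad U_w=(9\gamma^2-2\Theta+1)^{1/2},
\]
and let $e=(e_1,e_2)$ be the unit vector with $e_1=-U_w/(\Theta-1)$ and $e_2>0$. Put
\[
L=\frac3{e_2},\qquad\tau_w=-\frac{8\gamma}3e_1e_2,\qquad n=e_2x-e_1y,\qquad s=e\cdot z.
\]
Then $\nabla^\perp n=e$, and functions of $n$ with period $3$ are defined on $\cC$. As $w\to0$,
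\begin{align}\label{lim}
U_w\to\sqrt{8/3},\qquad e_2\to\sqrt{5/8},\qquad\tau_w\to\sqrt{5/3}.
\end{align}
Let $\Psi$ be the continuous function of period $3$ with $\Psi(0)=0$ and with slopes $-2,2,0$ on $(0,1)$, $(1,2)$, $(2,3)$. The flow $\Psi'(n)e$ consists of the three streams described in the introduction. We join it to a steady flow at the wall (superscript $W$), and to a flow at the front (superscript $F$) that is steady in the frame moving with velocity $e$.

\begin{pro}\label{P}
For small $w$ and all $\Lambda\ge\Lambda_0(w)$ there are a smooth function $\Psi_*$ of period $3$, smooth fields $(u^W,b^W,P^W)$ on $\cC\cap\{y\ge-\Lambda\}$, and smooth fields $(u^F,P^F)$ on $\cC$ with the following properties. The vector fields are divergence free, and $C$ does not depend on $w$ or $\Lambda$.

{\rm(a)} $\|\Psi_*'-\Psi'\|_{L^2(0,3)}\le1/\Lambda$, and
\[
\begin{array}{lll}
u^W=\Psi_*'(n)e,&P^W=0&\mbox{for }y\ge3\Lambda,\\
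u^F=\Psi_*'(n)e-e,&P^F=0&\mbox{for }y\le-3\Lambda,\\
u^F=U_w\ex-e,&P^F=\mbox{const}&\mbox{for }y\ge\Lambda.
\end{array}
\]

{\rm(b)} The supports of $u^W$ and $b^W$ are disjoint, $u^W=0$ near $y=-\Lambda$, $b^W=0$ for $y\ge0$, and $|b^W|\le C$. On the line $y=-\Lambda$, the function $\beta=b^W_2$ has smooth absolute value, and
\begin{align}\label{hart}
b_1^W=b_*\sgn\beta\ \mbox{ where }\beta\ne0,\qquad\frac{b_*}L\int_0^L|\beta|\,dx=\tau_w.
\end{align}

{\rm(c)} We have
\[
\|\cR(u^W,b^W,P^W)\|^2+\|\cR(u^F,0,P^F)\|^2\le\frac{Cw^2}\Lambda,\qquad
\int_{|y|\le3\Lambda}\big(|u^W|^2+|u^F|^2\big)\le C\Lambda.
\]
\end{pro}
\pf We first divide $\cC$ into \emph{ducts}, which carry exact potential solutions, and \emph{bodies}, in which $u=b=0$. At this stage neighbouring streams are separated by gaps of width $2w$.

\emph{Step 1. The front.} Place the sets of Lemma \ref{L3} with axis $n=2$, opening in the direction $-e$. The duct $\mathsf O\setminus\mathsf K$ carries the potential flow that tends to $\gamma e$ in $1+w<n<2-w$ and to $-\gamma e$ in $2+w<n<3-w$. Its pressure is $P=(\gamma^2-|u|^2)/2$.

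Choose a smooth, closed, simply connected set $\mathsf B\subset\{1-w\le n\le3+w\}$ which is bounded above, contains $\mathsf O$ in its interior, and coincides with this strip for large negative $y$. The second duct is $\cC\setminus\mathsf B$. It carries a potential flow, tangent to $\partial\mathsf B$, which tends to
\[
u_\infty=U_w\ex-e=(-\Theta e_1,-e_2)
\]
as $y\to+\infty$, and to $-3\gamma e$ in $w<n<1-w$ as $y\to-\infty$. Indeed, both limits have flux $-3$ per period. So there is a smooth stream function, constant on each lift of $\partial\mathsf B$, which gives these uniform flows exactly near the two ends. Subtracting the finite-energy solution of a Dirichlet problem with compactly supported source makes it harmonic. By separation of variables, the limits are attained exponentially, with all derivatives. Here $P=(9\gamma^2-|u|^2)/2$, with upstream limit $P_\infty=(9\gamma^2-|u_\infty|^2)/2$.

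The bodies are the \emph{splitter} $\mathsf K$ and the \emph{blade} $\mathsf B\setminus\mathsf O$. Extend $P$ smoothly into them, keeping the exponential convergence. The momentum flux
\[
\Pi=u\otimes u-b\otimes b+PI
\]
has divergence $0$ in the ducts and $\nabla P$ in the bodies, with no singular part. The horizontal mean of $\Pi\ey$ tends to $(\Theta e_1e_2,\ e_2^2+P_\infty)$ upstream. Downstream it tends to $\frac{\gamma}{3}(9+1+1)e_2e=\Theta e_2e$. The first components agree. The second components agree precisely when
\[
(\Theta-1)^2e_1^2=9\gamma^2-2\Theta+1,
\]
which is the definition of $e_1$. Hence the total force on the bodies is zero. By (\ref{free}), the force on each of them is zero.

\emph{Step 2. The wall.} Place the sets of Lemma \ref{L3} in $\{y>0\}$ with axis $n=1$, opening in the direction $e$. Let the flow tend to $-2\gamma e$ in $w<n<1-w$ and to $2\gamma e$ in $1+w<n<2-w$, with $P=(4\gamma^2-|u|^2)/2$.

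Put $\beta_0=2\tau_w/b_*$ and $b_0=(b_*,\beta_0)$. In $\{y<-1\}$ place the sets of Lemma \ref{L3} for the fixed value $1/8$ of its parameter, dilated by $L\beta_0/(3|b_0|)$ and opening in the direction $-b_0$. The two straight legs of this duct cover half of each horizontal line. Let it carry no velocity, and the potential field $b=\nabla^\perp a$ that tends to $b_0$ in one leg and to $-b_0$ in the other. Then $|b|\le C$, and $\cR=0$ in this duct with
\[
P=P_-+\tfrac12(|b|^2-|b_0|^2),\qquad P_-=\tfrac{8\gamma}3e_2^2+\tfrac12\beta_0^2.
\]
The bodies are the two splitters and one remaining body, which winds around $\cC$. Extend $P$ as before, with limits $0$ above and $P_-$ below. The mean of $\Pi\ey$ tends to $(-\tau_w,\frac{8\gamma}3e_2^2)$ at both ends. So again the force on each body is zero.

\emph{Step 3. Truncation and equilibrium.} Put $\ell=\Lambda^{1/5}$. In $\ell\le|y|\le2\ell$, cut off the differences between the stream functions and the pressure and their limiting forms. The duct boundaries remain streamlines, and the error in $\cR$ is $O(e^{-c_w\ell})$ for some $c_w>0$. Round off the straight tails of the bodies near $|y|=3\ell$, except for one tail of the blade, which is rounded off near $|y|=3\Lambda^{2/5}$. The discarded parts are fluid at rest with constant pressure.

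We next arrange that every body $\Sigma$ satisfies
\begin{align}\label{equil}
\int_{\partial\Sigma}P\,dz=0,\qquad\mbox{and}\qquad\int_{\partial\Sigma}P\,z\cdot dz=0\ \mbox{ if $\Sigma$ is simply connected}.
\end{align}
These conditions express the vanishing of the force and of the torque. By Steps 1 and 2 and the symmetry of the splitters, all these integrals are exponentially small, except the torque on the blade, which is bounded by $C_w$. To cancel that torque, add to $P$ a bounded multiple of
\[
\Lambda^{-4/5}\vartheta(\Lambda^{-2/5}s)\rho(n).
\]
Here $\rho$ is a cutoff around one side of the long tail, and $\vartheta\in C_c^\infty(-2,-1)$ has zero mean and nonzero first moment. The gradient of this term has squared norm at most $C_w\Lambda^{-6/5}$. The remaining exponentially small defects are cancelled by adding multiples of fixed bump functions, which is possible as in Step 1 of Lemma \ref{L2}.

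We now check the hypothesis (\ref{airy}). For a simply connected body, subtract from $P$ its constant value in the tails, so that $\int_{\partial\Sigma}|P|\le C_w$. Define $g=\int P\,dz$ and $\phi=\int g\cdot dz$ along $\partial\Sigma$. They are single-valued by (\ref{equil}), and $|g|\le C_w$, $|\phi|\le C_w\Lambda^{2/5}$. Let $d$ be the signed distance to $\partial\Sigma$, and put $\Phi=\chi(d)(\phi+d\,g\cdot\sN)$ with a cutoff $\chi$ independent of $\Lambda$. Then (\ref{airy}) holds, with $M$ and $|\Sigma|$ at most $C_w\Lambda^{2/5}$.

For the annular body, define $g$ and $\phi$ in the same way on the lifts of its two boundary curves. By (\ref{equil}), $g$ gains the same vector $\mathbf a$ over one period on both curves. Hence $\phi$ gains $\mathbf a\cdot z+a_\pm$, with constants $a_\pm=O(\ell^2)$. After adding a multiple of $x$ to the data on one curve, $a_+=a_-$. Subtract a quadratic polynomial with this same increment, extend the resulting periodic data as above, and add the polynomial back. This gives (\ref{airy}) with $M\le C_w\ell^3$, while $|\Sigma|\le C_w\ell$. Thus for every body
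\begin{align}\label{ebody}
(4M+3)|\Sigma|\le C_w\Lambda^{4/5}.
\end{align}

\emph{Step 4. Closing the gaps.} This is done in $-2\Lambda\le y\le-\Lambda$ for the front, and in $\Lambda\le y\le2\Lambda$ for the wall. Let $\Gamma(y)$ pass smoothly from $\gamma$ at $|y|=\Lambda$ to $1$ at $|y|=2\Lambda$, with $|\Gamma'|+|\Gamma''|\le Cw/\Lambda$. For $j=1,2,3$, let the $j$-th stream occupy $|n-j+\frac12|<1/(2\Gamma)$, with stream function
\[
k_j\,\Gamma(y)\,(n-j+\tfrac12)+\mbox{const}.
\]
Here $(k_1,k_2,k_3)=(-3,1,-1)$ for the front and $(-2,2,0)$ for the wall. In the gaps $u=0$, and $P=0$ throughout. The boundaries of the streams are streamlines, and $|u\cdot\nabla u|\le Cw/\Lambda$ in each stream. This contributes $Cw^2/\Lambda$ to $\|\cR\|^2$. Beyond $|y|=2\Lambda$ the stream function is $\Psi(n)-n$ for the front and $\Psi(n)$ for the wall.

\emph{Step 5. Smoothing.} Fix a smooth nondecreasing $G$ with $G=0$ on $(-\infty,\frac12]$ and $G(d)=d$ for $d\ge1$. Near a boundary curve of a duct, write its stream function, or the flux function $a$, as $\psi_0+d\,\varphi$. Here $\psi_0$ is constant, $d$ is the distance to the curve, and $\varphi$ is smooth. Replace it by
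\[
\psi_0+\theta G(d/\theta)\varphi.
\]
The new field vanishes for $d<\theta/2$. In the layer $d<\theta$ it is bounded, its component along $\nabla d$ is $O(\theta)$, and its derivative along $\nabla^\perp d$ is bounded. So $u\cdot\nabla u$ and $b\cdot\nabla b$ remain bounded there. Both vanish wherever the duct is straight and the original field is uniform. The error in $\cR$ is therefore $O(\sqrt\theta)$ in $L^2$, for fixed $w$ and $\Lambda$.

The two outgoing stream functions become $\Psi_*(n)-n$ and $\tilde\Psi(n)$. The smooth periodic functions $\Psi_*$ and $\tilde\Psi$ equal $\Psi$ outside the $\theta$-neighbourhood of the integers. Inside it they differ by $O(\theta)$, and their first and second derivatives are $O(1)$ and $O(1/\theta)$. In the wall flow use
\[
\chi(y)\tilde\Psi(n)+(1-\chi(y))\Psi_*(n),
\]
where $\chi$ falls from $1$ to $0$ on $[2\Lambda+1,2\Lambda+2]$. Since $u\cdot\nabla n=O(\theta)$, the error is again $O(\sqrt\theta)$. This proves (a) for small $\theta$.

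\emph{Step 6. The feet of the magnetic legs.} On the line $y=-\Lambda$, the relation $b_1=b_*\sgn b_2$ holds except in the four smoothing layers at the edges of the legs. Move the origin to a point where an edge meets this line. Nearby $u=0$, the pressure is constant, and
\[
a=\mbox{const}+\varsigma\iota\beta_0\theta'\,G\big(\iota(x-\kappa y)/\theta'\big),\qquad\kappa=b_*/\beta_0.
\]
Here $\theta'=\theta|b_0|/\beta_0$, $\varsigma=\pm1$ is the sign of $b_2$ in the leg, and $\iota=\pm1$ indicates on which side the leg lies. Fix a small $r_1$, take $0<\alpha<1$, and replace $x$ in this formula by
\[
X=x\big(1-(1-\alpha)\zeta_K(r)\big).
\]
A function of $X-\kappa y$ has the same field lines as $X-\kappa y$ itself. Hence $|b\cdot\nabla b|\le C|\nabla^2X|$, uniformly in $\theta$, and (\ref{log}) gives $\|b\cdot\nabla b\|^2\le C/K$ near the foot. On $y=0$ we have $X_y=0$ and $X_x\ge\alpha$, so
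\[
b_1=\varsigma b_*G',\qquad b_2=\varsigma\beta_0X_xG'.
\]

Near the origin, $X=\alpha x$. Let $\chi_1=1$ on $[0,\infty)$ and $\chi_1=0$ on $(-\infty,-1]$, and let $\chi_2$ be a compactly supported cutoff equal to $1$ near $0$. Add to $a$ the function
\[
\varsigma b_*\,y\,\chi_2(y/\theta')\,(G'-\chi_1)(\iota\alpha x/\theta').
\]
It is supported in a box $|x|\le\theta'/\alpha$, $y\le C\theta'$, which for small $\theta$ lies in the region where $X=\alpha x$. On $y=0$ it leaves $b_2$ unchanged and makes $b_1=\varsigma b_*$ wherever $b_2\ne0$. In the box, $b_1=O(1)$ and $b_2=O(\alpha)$, while $\partial_x$ and $\partial_y$ cost factors $\alpha/\theta'$ and $1/\theta'$. So $b\cdot\nabla b=O(\alpha/\theta')$ there, and its squared norm is $O(\alpha)$.

Do this at all four feet. Then $\beta$ has constant sign on each of two disjoint closed intervals and vanishes elsewhere, so $|\beta|$ is smooth. The flux through each leg has not changed. The mean of $|\beta|$ is therefore $\beta_0/2$, which gives (\ref{hart}). The field $b$ is still bounded by $C$. Choose $K$ large and $\alpha$ small, and then $\theta$ small, so that Steps 5 and 6 contribute at most $\Lambda^{-2}$ to $\|\cR\|^2$.

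\emph{Step 7. Removing the bodies.} Apply Lemma \ref{L2} to each body, with $\delta=1/\Lambda$ and with $\mathcal O$ its $\theta/4$-neighbourhood. Add the resulting $v$ and $\pi$ to $u$ and $P$. The supports of the fields $v$ are disjoint from each other and from those of the duct fields, so there are no cross terms, and (b) holds. The term $\nabla P$ in each body is cancelled up to $\delta$. Collecting the errors,
\[
\|\cR\|^2\le Cw^2\Lambda^{-1}+C_w\Lambda^{-6/5}.
\]
By (\ref{ebody}), the integral of $|u|^2$ over $|y|\le3\Lambda$ is at most $C\Lambda+C_w\Lambda^{4/5}$. This proves (c) for large $\Lambda$. \qed

\section{The Proof of Theorem \ref{THM}}
The change $(u,b)(t)\mapsto k(u,b)(kt)$, $(\nu,\eta)\mapsto k(\nu,\eta)$ preserves the statement. We may thus assume $U-V=\sqrt{8/3}$. Then $c=\sqrt{5/8}$, and (\ref{lim}) becomes
\begin{align}\label{lim2}
V+U_w\to U,\qquad e_2\to c,\qquad\tau_w\to c(U-V).
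\end{align}

\emph{Step 1. An ideal flow with a small force.} Fix a small $w$. Choose $\varepsilon>0$ so that $1/(\varepsilon L)$ is an integer and $\Lambda=w/\varepsilon\ge\max(1,\Lambda_0(w))$. For $t\ge0$ define $(u,b,P)$ on $\cC\cap\{y\ge-\Lambda\}$ to be $(u^W,b^W,P^W)$ for $y\le4\Lambda$, and to be
\[
\big(e+u^F,\ 0,\ P^F\big)\big(z-(t+7\Lambda/e_2)e\big)\qquad\mbox{for }y\ge3\Lambda.
\]
The definitions agree on the overlap, by Proposition \ref{P}(a) and because $n$ is invariant under translation along $e$. The ideal induction equation holds exactly, since $b$ is steady and $u=0$ on its support. The residual of the ideal momentum equation consists of $\cR(u^W,b^W,P^W)$ and a translate of $\cR(u^F,0,P^F)$.

For $0\le y\le1/2$ set
\[
(\bar u-V\ex,\ \bar b,\ \bar P)(t,x,y)=(u,b,P)\Big(\frac t\varepsilon,\frac{x-Vt}\varepsilon,\frac y\varepsilon-\Lambda\Big).
\]
For $y\ge e_2t+9w$, this is the uniform flow $(V+U_w)\ex$ with constant pressure. If $w$ is small, then $e_2T+9w<1/2$, and reflection across $y=1/2$ gives smooth fields on $[0,T]\times\overline\Omega$. They solve (\ref{MHD}) with $\nu=\eta=0$, $g=0$ and a force $\bar f$. The $L^2$ norm of the residual over one period is invariant under the rescaling, and there are $1/(\varepsilon L)$ periods. Hence
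\begin{align}\label{fbar}
\sup_t\|\bar f\|_{L^2(\Omega)}^2\le\frac C\varepsilon\cdot\frac{w^2}\Lambda=Cw.
\end{align}

The field $\bar b$ is bounded by $C$ and is supported within distance $w$ of the walls. By Proposition \ref{P}(c), the layers $y\le4w$ and $e_2t+5w\le y\le e_2t+9w$ carry energy at most $Cw$. Between them, $\bar u-V\ex$ equals $\Psi_*'e$, evaluated at the rescaled phase. This field has period $\varepsilon L\le Cw$ in $x$ and mean zero, and its mean square tends to $8/3=(U-V)^2$. So, as $w\to0$, we have $\bar u(0)\to U\ex$ in $L^2$, the field $\bar u(t)$ has the weak limit stated in (ii), and
\begin{align}\label{sepbar}
\|\bar u(t)-U\ex\|_{L^2}^2\to2ct\cdot2(U-V)^2=\frac{\sqrt{15}}2(U-V)^3t.
\end{align}

\emph{Step 2. The Hartmann layers.} Now $w$ and $\varepsilon$ are fixed and $\nu\to0$. Constants in this step may depend on $w$ and $\varepsilon$. We treat the lower wall, the upper one being symmetric. In the frame moving with velocity $V\ex$, the wall has velocity $-V\ex$, the field $\bar b$ is steady, and $\bar u=0$ for $y\le y_0$, where $0<y_0<w$. Put
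\[
h(x)=\bar b_1(x,0),\quad\beta(x)=\bar b_2(x,0),\quad\omega=\sqrt{\nu\eta},\quad\lambda(x)=(\beta^2+\omega^{4/5})^{1/2},\quad Y=\frac{\lambda y}\omega.
\]
Let $\chi(y)$ equal $1$ near $0$ and vanish for $y\ge y_0$. Define $P^\nu=\bar P$ and
\[
\cZ=\chi(y)\frac\omega\lambda\big(1-e^{-Y}\big),\qquad u^\nu=\bar u+\nabla^\perp(V\cZ),\qquad b^\nu=\bar b+\nabla^\perp(h\cZ).
\]
On the wall, $\cZ=0$ and $\partial_y\cZ=1$, so (\ref{BC}) holds in the original frame. Define $f^\nu$ and $g^\nu$ by (\ref{MHD}). Then $\dv g^\nu=0$.

Since $|\beta|$ is smooth, periodic and nonnegative, $|\beta'|^2\le C|\beta|$. Differentiating $\lambda^2=\beta^2+\omega^{4/5}$ then gives $|\partial_x^j\lambda|\le C\lambda^{1-j/2}$ for $j\le3$. It follows that, for $j\le3$ and $1\le i\le3$,
\begin{align}\label{Z}
|\partial_x^j\cZ|\le C\omega\lambda^{-1-j/2},\qquad
|\partial_x^j\partial_y^i\cZ|\le C\lambda^{-j/2}\Big(\frac\lambda\omega\Big)^{i-1}e^{-Y/2}+C\omega\lambda^{-1-j/2}.
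\end{align}
Also $\lambda\ge\omega^{2/5}$ and $|\bar b_2-\beta|\le Cy$. By (\ref{Z}), each of
\[
|\nabla\cZ|,\quad\cZ_{xx},\quad\cZ_{xy},\quad\cZ_x\cZ_{yy},\quad y\cZ_{yy},\quad\omega\cZ_{xxx},\quad\omega\cZ_{xxy},\quad\omega\cZ_{xyy}
\]
is bounded by $C(\lambda^{-1/2}e^{-Y/2}+\omega^{1/5})$. The square of this bound has integral at most $C\omega^{1/5}$, because $\omega/\lambda^2\le\omega^{1/5}$. Moreover, $\nabla\cZ$ is bounded, and $\nu\Delta\bar u$, $\eta\Delta\bar b$ are $O(\omega)$. This controls all terms of $f^\nu-\bar f$ and $g^\nu$ except the leading normal derivatives in their first components. Using $\nu V/\omega=b_*$ and $\eta b_*/\omega=V$, these are
\begin{align*}
-\beta\,\partial_y(-he^{-Y})-\nu\,\partial_y^2(-Ve^{-Y})&=\frac\lambda\omega\,(b_*\lambda-\beta h)\,e^{-Y},\\
-\beta\,\partial_y(-Ve^{-Y})-\eta\,\partial_y^2(-he^{-Y})&=\frac\lambda\omega\,\frac V{b_*}\,(h\lambda-b_*\beta)\,e^{-Y}.
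\end{align*}
Where $\beta\ne0$ we have $h=b_*\sgn\beta$ by (\ref{hart}), and $\lambda(\lambda-|\beta|)\le\omega^{4/5}$. Where $\beta=0$ we have $\lambda^2=\omega^{4/5}$. So both expressions are bounded by $C\omega^{-1/5}e^{-Y}$, whose square has integral at most $C\omega^{-2/5}\omega^{3/5}$. Therefore
\begin{align}\label{err}
\sup_t\big(\|f^\nu-\bar f\|_{L^2}+\|g^\nu\|_{L^2}+\|u^\nu-\bar u\|_{L^2}+\|b^\nu-\bar b\|_{L^2}\big)\le C\omega^{1/10}.
\end{align}
In addition, $|b^\nu|\le2\sup|\bar b|+o(1)$, and $b^\nu$ is supported within distance $w$ of the walls.

On the wall, $\nu\partial_yu_1^\nu=b_*\lambda$, whose mean tends to $\tau_w$ by (\ref{hart}). By (\ref{Z}), only the normal derivatives of the exponential profiles contribute to the limiting dissipation rate. At each wall they give
\[
\int_0^1(\nu V^2+\eta h^2)\frac\lambda{2\omega}\,dx\to b_*V\int_0^1|\beta|\,dx=V\tau_w.
\]

\emph{Step 3. Conclusion.} Take a sequence $w_m\to0$. Choose $\nu_m$ decreasing to $0$ so that, for $w=w_m$ and $\nu\le\nu_m$, all the errors in Step 2 are at most $1/m$, uniformly in $t$. For $\nu_{m+1}<\nu\le\nu_m$, use the solution constructed with $w=w_m$. Then (i) and (ii) follow from Step 1 and (\ref{err}), and (iii) follows from Step 2 and (\ref{lim2}). This proves Theorem \ref{THM}. \qed

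\begin{thebibliography}{99}
\bibitem{BBT} C. Bardos, D. W. Boutros, E. S. Titi, Anomalous dissipation in a boundary-driven incompressible fluid, arXiv:2612.20071.
\bibitem{BSW} C. Bardos, L. Sz\'ekelyhidi Jr., E. Wiedemann, Non-uniqueness for the Euler equations: the effect of the boundary, Russian Math. Surveys 69 (2014).
\bibitem{BD} E. Bru\`e, C. De Lellis, Anomalous dissipation for the forced 3D Navier--Stokes equations, Comm. Math. Phys. 400 (2023).
\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., Dissipative continuous Euler flows, Invent. Math. 193 (2013).
\bibitem{DDG} B. Desjardins, E. Dormy, E. Grenier, Stability of mixed Ekman--Hartmann boundary layers, Nonlinearity 12 (1999).
\bibitem{GMM} D. G\'erard-Varet, Y. Maekawa, N. Masmoudi, Gevrey stability of Prandtl expansions for 2-dimensional Navier--Stokes flows, Duke Math. J. 167 (2018).
\bibitem{GP} D. G\'erard-Varet, M. Prestipino, Formal derivation and stability analysis of boundary layer models in MHD, Z. Angew. Math. Phys. 68 (2017).
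\bibitem{G} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000).
\bibitem{GN} E. Grenier, T. Nguyen, $L^\infty$ instability of Prandtl layers, Ann. PDE 5 (2019).
\bibitem{K} T. Kato, Remarks on zero viscosity limit for nonstationary Navier--Stokes flows with boundary, in: Seminar on Nonlinear Partial Differential Equations, MSRI Publ. 2, Springer, 1984.
\bibitem{LXY} C.-J. Liu, F. Xie, T. Yang, Justification of Prandtl ansatz for MHD boundary layer, SIAM J. Math. Anal. 51 (2019).
\bibitem{Mae} Y. Maekawa, On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane, Comm. Pure Appl. Math. 67 (2014).
\bibitem{Ma} P. Marti, Basic tools of reinforced concrete beam design, ACI Journal 82 (1985).
\bibitem{Mi} G. W. Milton, The set of forces that ideal trusses, or wire webs, under tension can support, arXiv:1705.00381.
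\bibitem{Mo} J.-J. Moreau, Proximit\'e et dualit\'e dans un espace hilbertien, Bull. Soc. Math. France 93 (1965).
\bibitem{NTTZ} \v S. Ne\v casov\'a, T. Tang, Y. Tang, L. Zhu, On the vanishing viscosity and magnetic diffusion limit for incompressible magnetohydrodynamics, arXiv:2607.13813.
\bibitem{SC} M. Sammartino, R. E. Caflisch, Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space, I and II, Comm. Math. Phys. 192 (1998).
\bibitem{Sh} A. Shnirelman, On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid, Journ\'ees \'Equations aux d\'eriv\'ees partielles (1999), Exp. 13.
\bibitem{St} K. Stewartson, On the motion of a non-conducting body through a perfectly conducting fluid, J. Fluid Mech. 8 (1960).
\bibitem{Sz} L. Sz\'ekelyhidi Jr., Weak solutions to the incompressible Euler equations with vortex sheet initial data, C. R. Math. Acad. Sci. Paris 349 (2011).
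\bibitem{VY1} A. Vasseur, J. Yang, Boundary vorticity estimates for Navier--Stokes and application to the inviscid limit, SIAM J. Math. Anal. 55 (2023).
\bibitem{VY2} A. Vasseur, J. Yang, Layer separation of the 3D incompressible Navier--Stokes equation in a bounded domain, Comm. Partial Differential Equations 49 (2024).
\bibitem{WX} S. Wang, Z. Xin, Boundary layer problems in the viscosity-diffusion vanishing limits for the incompressible MHD systems, arXiv:1706.07898.
\bibitem{XY} F. Xie, T. Yang, Global-in-time stability of 2D MHD boundary layer in the Prandtl--Hartmann regime, arXiv:1802.10494.
\end{thebibliography}
\end{document}
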